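\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Ad}{\mathrm{Ad}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{standassm}[thm]{Standing assumptions}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{obs}[thm]{Observation}

\begin{document}
\title[Rigidity of locally maximal sets]{Rigidity of locally maximal sets of Anosov diffeomorphisms via polynomial drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using polynomial drift along arbitrary continua, we classify the locally maximal invariant sets of Anosov diffeomorphisms of nilmanifolds. Up to conjugacy, each is a finite union of bundles of subnilmanifolds over subshifts of finite type.

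As applications, we answer Smale's question on the local structure of basic sets inside every known Anosov diffeomorphism, and we determine which invariant sets of a totally irreducible toral Anosov diffeomorphism can be enlarged to proper locally maximal ones.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we bring the drift arguments of M. Ratner~\cite{ratner} and G. Margulis~\cite{margulis} to bear on the topology of hyperbolic sets.
The problem of describing the compact invariant sets of an Anosov diffeomorphism goes back to Smale and Hirsch~\cite{hirsch}.
For a hyperbolic toral automorphism, Franks~\cite{franks} showed that such a set contains a coset of a subtorus as soon as it contains a $C^{2}$ arc, and Ma\~n\'e~\cite{mane} extended this to rectifiable arcs.
Some hypothesis is needed, since Hancock~\cite{hancock} and Przytycki~\cite{przytycki} constructed invariant sets of every dimension up to $d-2$ in $\T^{d}$; see also Fathi~\cite{fathi}.

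We solve the problem for the class of sets on which most of hyperbolic theory is built.

\begin{defn}
A compact set $\Lambda$ with $f(\Lambda)=\Lambda$ is \emph{locally maximal} if $\Lambda=\bigcap_{n\in\Z}f^{n}(O)$ for some neighborhood $O$ of $\Lambda$.
\end{defn}

Smale~\cite{smale} asked whether a basic set is locally the product of a manifold and a Cantor set. For general diffeomorphisms this is false~\cite{guckenheimer,jones}. We show that inside the known Anosov diffeomorphisms it is true, for an algebraic reason.

\begin{standassm}\label{standassm}
Unless stated otherwise:
\begin{itemize}
\item $N$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice in $N$, and $M=N/\Gamma$.
\item $f:M\to M$ is a \emph{hyperbolic affine map}. That is, $f$ is a diffeomorphism with $f(gx)=A(g)f(x)$, where $A$ is an automorphism of $N$ whose derivative has no eigenvalue of modulus one.
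\end{itemize}
\end{standassm}

By the theorem of Franks and Manning~\cite{manning}, every Anosov diffeomorphism of a nilmanifold is topologically conjugate to such a map.
A \emph{subnilmanifold} is a compact orbit of a connected Lie subgroup of $N$.

\begin{defn}\label{def:block}
Let $H\lhd P$ be connected $A$-invariant subgroups of $N$. Let $X$ be a compact $f$-invariant orbit of $P$ on which the orbits of $H$ are compact. Then $H\backslash X$ is a nilmanifold, and $f$ induces a hyperbolic affine map on it.
A \emph{block} for $f$ is the full preimage in $X$ of a totally disconnected, locally maximal subset $T$ of $H\backslash X$.
\end{defn}

The dynamics on $T$ is conjugate to a subshift of finite type~\cite{walters}. A block is a locally trivial bundle over $T$, and its connected components are the orbits of $H$.
Our main result is the following.

\begin{thm}\label{thm:main}
Under Assumptions~\ref{standassm}, a compact invariant set $\Lambda\subset M$ is locally maximal if and only if, for some $m\geq1$, it is a finite disjoint union of blocks for $f^{m}$.
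In particular, every connected component of a locally maximal set is a subnilmanifold.
\end{thm}

No transitivity, regularity or local connectedness of $\Lambda$ is assumed.
Every known Anosov diffeomorphism is topologically conjugate to one on an infranilmanifold, so the next corollary covers all of them.
Recall that a \emph{Smale space} is an expansive homeomorphism of a compact metric space with the shadowing property.

\begin{cor}\label{cor:infranil}
Let $f$ be an Anosov diffeomorphism of an infranilmanifold, and let $\Lambda$ be a compact invariant set. Assume that $\Lambda$ is locally maximal or, equivalently, that $f|_{\Lambda}$ is a Smale space.
Then $\Lambda$ is locally the product of a manifold and a totally disconnected set. Each component of $\Lambda$ is a closed topological manifold finitely covered by a nilmanifold.
\end{cor}

Thus a connected Smale space that is not a manifold, such as the Smale--Williams solenoid or the Plykin attractor, is not a subsystem of any known Anosov diffeomorphism.

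A hyperbolic set $K$ is \emph{premaximal} if every neighborhood of $K$ contains a locally maximal set containing $K$.
Katok and Hasselblatt~\cite{katok} asked whether all hyperbolic sets are premaximal. Anosov~\cite{anosov} proved that the totally disconnected ones are. Counterexamples were found by Crovisier~\cite{crovisier} in a toral automorphism of $\T^{4}$, by Fisher~\cite{fisher} for other diffeomorphisms, and by da Luz~\cite{daluz} in automorphisms of $\T^{3}$.
Call an Anosov diffeomorphism of $\T^{d}$ \emph{totally irreducible} if every positive power of its action on $H_{1}(\T^{d},\Z)$ has irreducible characteristic polynomial. For these maps Anosov's sufficient condition is also necessary.

\begin{thm}\label{thm:premaximal}
\begin{enumerate}
\item Under Assumptions~\ref{standassm}, every component of a premaximal set is a subnilmanifold.
\item Let $f$ be a totally irreducible Anosov diffeomorphism of $\T^{d}$, and let $K\neq\T^{d}$ be compact and invariant. The following are equivalent: $K$ is premaximal; $K$ lies in a locally maximal set other than $\T^{d}$; $K$ is totally disconnected.
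\end{enumerate}
\end{thm}

To our knowledge, the closest earlier results are the following.
Zeghib~\cite{zeghib} studied closed invariant topological submanifolds of Anosov systems with global product structure.
Nekrashevych~\cite{nekrashevych} showed that a connected, locally connected Smale space having a global splitting with torsion-free nilpotent deck group is an infranilmanifold automorphism.
Both assume local connectedness, which for us is part of the conclusion.
The arguments of Crovisier and da Luz treat particular sets in tori of low dimension. We share their starting point: local product structure allows a small stable displacement to be carried along a connected unstable set.

On a torus the displacement stays constant as it is carried along. On a nilmanifold it is sheared polynomially, and it may leave the range where the product structure applies.
Following Ratner and Margulis, we stop when it reaches a fixed small size and pass to a limit.
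Their arguments use the slow variation of a polynomial along a long interval. We have to move along an unknown continuum, and a polynomial that is bounded on a thin set need not vary slowly there.
We restore slow variation by choosing the continuum inside a subgroup of the least possible dimension (Lemma~\ref{lem:bounded-fixed}).
We make no claim about flows, or about hypothetical Anosov diffeomorphisms of other manifolds.

\subsection*{Organization of the paper}
In \S\ref{sec:background} we collect the standard results that we use.
In \S\ref{sec:displacements} we describe how stable displacements are transported inside $\Lambda$.
The core of the paper is \S\ref{sec:drift}, where an arbitrary continuum in $\Lambda$ is turned into a subnilmanifold.
In \S\ref{sec:invariance} we spread the resulting invariance to an open subset of $\Lambda$ and prove Theorem~\ref{thm:main}.
In \S\ref{sec:applications} we give examples and deduce the other statements.

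\section{Background from hyperbolic and homogeneous dynamics}\label{sec:background}

\subsection{Basics}
We refer to~\cite[Chapter II]{raghunathan} for lattices in nilpotent groups.
Connected Lie subgroups of $N$ are closed, and $\exp$ identifies each with its Lie algebra. A map is \emph{polynomial} if it is so in exponential coordinates.
Fix a right-invariant Riemannian metric on $N$, which descends to $M$, and put $|g|=d(e,g)$. Then $d(g,g')=|g'g^{-1}|$.

Let $U$ and $S$ be the unstable and stable subgroups of $A$. Their orbits are the unstable and stable manifolds of $f$.
Both groups act freely on $M$. Indeed, if $ux=x$, then $A^{-n}u$ fixes $f^{-n}x$ and tends to $e$, so $u=e$.

The product map $U\times S\to N$ is a polynomial bijection with polynomial inverse. This follows by induction on the nilpotency class, since the center is an $A$-invariant vector group.
The same holds for every connected $A$-invariant subgroup, and for quotients by such subgroups when they are normal.

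Let $N=N_{1}\supset N_{2}\supset\cdots$ be the lower central series.
The orbits of $N_{j}$ are the fibers of a map from $M$ to a compact quotient of $N/N_{j}$ by a lattice. Hence
\begin{equation}\label{eq:fiber}
gx\in N_{j}x\ \text{ and }\ |g|\text{ small}\quad\Longrightarrow\quad g\in N_{j},
\end{equation}
uniformly in $x$.
Conjugation acts trivially on the vector group $N_{j}/N_{j+1}$. So the image of $N_{j}\cap\mathrm{Stab}(x)$ in it is a lattice $\Gamma_{j}$ which does not depend on $x$, and $A\Gamma_{j}=\Gamma_{j}$.

If $Hx$ is a subnilmanifold, the normalizer $P$ of $H$ is connected and $Px$ is compact, because the normalizer of a rational subalgebra is rational.

\subsection{Local product structure}
A compact invariant set $\Lambda$ is locally maximal if and only if it has local product structure~\cite[\S\S6.4, 18.4]{katok}. Here this means that, for some $\varepsilon_{0}>0$ and all $u\in U$, $s\in S$ with $|u|,|s|\leq\varepsilon_{0}$,
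\begin{equation}\label{eq:lps}
x\in\Lambda\ \text{ and }\ usx\in\Lambda\quad\Longrightarrow\quad sx\in\Lambda.
\end{equation}
Exchanging the two points gives the same statement with $U$ and $S$ interchanged.
The property does not change when $f$ is replaced by a nonzero power. It passes to finite intersections and to relatively open and closed subsets.

\subsection{Polynomial orbits}
We use two results from homogeneous dynamics, stated for nilmanifolds only.

\begin{thm}[Shah~\cite{shah}]\label{thm:shah}
If $p:\R\to N$ is polynomial and $x\in M$, the closure of $p(\R)x$ is a subnilmanifold.
\end{thm}

\begin{thm}[Mozes--Shah~\cite{mozes-shah}]\label{thm:ms}
Let $Y_{i}$ be subnilmanifolds of positive dimension. Along a subsequence, $Y_{i}$ converges in the Hausdorff metric to a subnilmanifold $Y$, and $Y_{i}\subset g_{i}Y$ for some $g_{i}\to e$.
\end{thm}

This is~\cite[Theorem 1.1]{mozes-shah} applied to the Haar measures of the $Y_{i}$, each of which is ergodic for a one-parameter subgroup. The inclusion shows that the support of the limit measure is the Hausdorff limit of the $Y_{i}$, and so is connected.

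\subsection{Continua}
A \emph{continuum} is a compact connected set. It is \emph{nontrivial} if it has more than one point.
We recall the boundary bumping lemma.

\begin{lem}\label{lem:bumping}
Let $X$ be a connected, locally compact metric space and let $Z\neq X$ be closed. Every compact component of $Z$ meets the boundary of $Z$ in $X$.
\end{lem}
\begin{proof}
A compact component has arbitrarily small neighborhoods in $Z$ which are compact and relatively open. If it missed the boundary, one of these would be open and closed in $X$.
\end{proof}

\begin{lem}\label{lem:limit}
Let $C_{i}\subset N$ be closed connected sets containing $e$, with $\sup_{g\in C_{i}}|g|\to\infty$ (infinite values are allowed).
After passing to a subsequence, there is a closed, connected, unbounded set $C\ni e$, each point of which is a limit of points $c_{i}\in C_{i}$.
\end{lem}
\begin{proof}
For an integer $R\geq1$, let $C_{i}^{R}$ be the component of $e$ in $C_{i}\cap\{|g|\leq R\}$. For large $i$ it contains a point with $|g|=R$, by Lemma~\ref{lem:bumping}.
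Along a diagonal subsequence, $C_{i}^{R}$ converges to a continuum $C^{R}$ for every $R$. Take for $C$ the closure of $\bigcup_{R}C^{R}$.
\end{proof}

\section{Stable displacements}\label{sec:displacements}

From now until the end of \S\ref{sec:invariance}, $\Lambda$ is a locally maximal set. For $x\in\Lambda$ put
\[
V(x)=\{s\in S\mid sx\in\Lambda\}.
\]
For $g\in N$ and $s\in S$, let $g*s$ be the unique element of $S$ such that
\begin{equation}\label{eq:action}
sg^{-1}\in U\cdot(g*s).
\end{equation}
This is the natural action of $N$ on $U\backslash N\simeq S$. It is a left action, and it is polynomial in $(g,s)$.
Geometrically, $(g*s)gx$ is the point where the unstable manifold of $sx$ meets the stable manifold of $gx$.

\begin{obs}\label{obs:action}
\begin{enumerate}
\item $g*e=e$ if and only if $g\in U$.
\item If $g,s\in N_{j}$, then $g*s\in N_{j}$.
\item If $u\in U\cap N_{j}$ and $s\in S$, then $u*s\in sN_{j+1}$.
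\item If $z\in S$ is central, then $g*(zs)=z\,(g*s)$.
\end{enumerate}
\end{obs}
All four follow from uniqueness of the factorization $N=US$. For (3), work in $N/N_{j+1}$, where $u$ is central.

Fix $0<\varepsilon<1$ so small that, whenever $|g|,|s|\leq\varepsilon$, both factors of $sg^{-1}\in US$ have size at most $\varepsilon_{0}$.

\begin{lem}\label{lem:transport}
Let $x\in\Lambda$ and $s\in V(x)$.
\begin{enumerate}
\item If $gx\in\Lambda$ and $|g|,|s|\leq\varepsilon$, then $g*s\in V(gx)$.
\item Let $C\subset U$ be connected, with $e\in C$ and $Cx\subset\Lambda$. If $|u*s|\leq\varepsilon$ for all $u\in C$, then $u*s\in V(ux)$ for all $u\in C$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), write $sg^{-1}=u\,(g*s)$. Both $gx$ and $sx=u\,(g*s)\,gx$ lie in $\Lambda$, so~\eqref{eq:lps} applies.
For (2), join $e$ to $u$ by a finite chain in $C$ with steps of length at most $\varepsilon$, and apply (1) at each step.
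\end{proof}

\begin{defn}
If $\Lambda$ is not totally disconnected, its \emph{depth} is the largest $j$ such that $\Lambda$ contains a nontrivial continuum lying in a single orbit of $N_{j}$.
\end{defn}

\section{Drift along continua}\label{sec:drift}

The goal of this section is the following proposition.

\begin{prop}\label{prop:existence}
If $\Lambda$ has depth $j$, it contains a subnilmanifold $Hx$ with $H\subset N_{j}$ and $\dim H\geq1$.
\end{prop}

\subsection{Choice of a subgroup}
By Lemma~\ref{lem:bumping} and~\eqref{eq:fiber}, $\Lambda$ contains a set $Qx$, where $Q\subset N_{j}$ is an arbitrarily small nontrivial continuum containing $e$.
Write $g=u(g)s(g)$ for $g\in Q$. Both factors lie in $N_{j}$, and $s(g)x\in\Lambda$ by~\eqref{eq:lps}.
Either $s(Q)$ is a nontrivial continuum, or $Q\subset U$.
After replacing $f$ by $f^{-1}$ if necessary, we may therefore assume that $Q\subset U\cap N_{j}$.

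Call a connected subgroup $L\subset U\cap N_{j}$ \emph{admissible} if $Cx\subset\Lambda$ for some $x$ and some closed connected set $C$ with $\{e\}\subsetneq C\subset L$.
We have just seen that $U\cap N_{j}$ is admissible. Let $\ell\geq1$ be the least dimension of an admissible subgroup.

\begin{defn}
An \emph{$L$-ray at $x$} is a closed, connected, unbounded set $C\subset L$ with $e\in C$ and $Cx\subset\Lambda$.
\end{defn}

A ray need not contain any arc. If $C$ is an $L$-ray at $x$ and $u\in C$, then $Cu^{-1}$ is an $L$-ray at $ux$.

Take an admissible subgroup of dimension $\ell$, with a corresponding pair $(C,x)$, and apply $A^{n}$ and $f^{n}$.
Along a subsequence the Lie algebras and the base points converge. By Lemma~\ref{lem:limit}, the limit subgroup has a ray.
\emph{We fix a connected subgroup $L\subset U\cap N_{j}$ of dimension $\ell$ which has a ray.}

\begin{lem}\label{lem:character}
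A nonzero continuous homomorphism $\chi:L\to\R$ is unbounded on every $L$-ray.
\end{lem}
\begin{proof}
Suppose that $\chi$ is bounded on a ray $C$ at $x$. The kernel $L'$ of $\chi$ is connected of dimension $\ell-1$, and $C\subset BL'$ for a compact set $B\subset L$. Hence
\[
A^{-n}C\subset(A^{-n}B)(A^{-n}L'),\qquad (A^{-n}C)f^{-n}x\subset\Lambda.
\]
The sets $A^{-n}C$ are unbounded, while $A^{-n}B$ shrinks to $e$.
Pass to a subsequence along which $f^{-n}x$ and the Lie algebras of $A^{-n}L'$ converge. By Lemma~\ref{lem:limit}, the limit subgroup is admissible. Its dimension is $\ell-1$, a contradiction.
\end{proof}

The next lemma replaces the fact that a bounded polynomial on a half-line is constant.

\begin{lem}\label{lem:bounded-fixed}
Let $s\in S$. If $u\mapsto u*s$ is bounded on some $L$-ray, then $u*s=s$ for all $u\in L$.
\end{lem}
\begin{proof}
Otherwise there is a largest $i$ such that $u*s\in N_{i}s$ for all $u\in L$. Put
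\[
\chi(u)=(u*s)s^{-1}N_{i+1}\in N_{i}/N_{i+1}.
\]
In $N/N_{i+1}$ the element $\chi(u)$ is central and belongs to the stable subgroup. By Observation~\ref{obs:action}(4), applied in this quotient,
\[
(u'u)*s=u'*(\chi(u)s)=\chi(u)\chi(u')s.
\]
So $\chi$ is a continuous homomorphism to a vector group. It is nonzero by the choice of $i$, and it is bounded on the ray. Composing it with a suitable linear functional contradicts Lemma~\ref{lem:character}.
\end{proof}

\subsection{Choice of a base point}
Let $E\subset\Lambda$ be the set of points at which there is an $L$-ray. It is nonempty, and it is compact by Lemma~\ref{lem:limit}. For $y\in\Lambda$ put
\[
F(y)=\{s\in V(y)\mid |s|\leq\varepsilon\ \text{ and }\ u*s=s\text{ for all }u\in L\}.
\]
These sets are compact and contain $e$, and the set of pairs $(y,s)$ with $s\in F(y)$ is closed.
Let $(z_{i})$ be a dense sequence in $\{s\in S\mid|s|\leq\varepsilon\}$. The function
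\[
y\mapsto\sum_{i}2^{-i}\,d(z_{i},F(y))
\]
is lower semicontinuous, so it attains its minimum on $E$ at some point $x$.
Write $F=F(x)$. If $y\in E$ and $F(y)\supset F$, then $F(y)=F$ by minimality.

Fix an $L$-ray $C$ at $x$. By Lemma~\ref{lem:transport}(2), $F(ux)\supset F$ for $u\in C$, and this inclusion passes to limit points. Since $\overline{Cx}\subset E$,
\begin{equation}\label{eq:F-constant}
F(y)=F\qquad\text{for all }y\in\overline{Cx}.
\end{equation}

\subsection{The drift argument}

\begin{lem}\label{lem:drift}
There is $0<\delta\leq\varepsilon$ such that, for every $y\in Cx$, each $s\in V(y)$ with $|s|\leq\delta$ belongs to $F$.
\end{lem}
\begin{proof}
Suppose not. By~\eqref{eq:F-constant}, there are points $y_{i}=v_{i}x$ with $v_{i}\in C$, and elements $s_{i}\in V(y_{i})$ not fixed by $L$, with $s_{i}\to e$.
Let $C_{i}=Cv_{i}^{-1}$, and let $Q_{i}$ be the component of $e$ in
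\[
\{u\in C_{i}\mid|u*s_{i}|\leq\varepsilon\}.
\]
If $Q_{i}$ were unbounded, it would be an $L$-ray, contradicting Lemma~\ref{lem:bounded-fixed}. So $Q_{i}$ is compact. By Lemma~\ref{lem:bumping}, it contains a point $u$ with $|u*s_{i}|=\varepsilon$.

The continua $D_{i}=Q_{i}*s_{i}$ lie in $s_{i}N_{j+1}$, by Observation~\ref{obs:action}(3). Along a subsequence they converge to a continuum $D\subset S\cap N_{j+1}$, which contains $e$ and a point of size $\varepsilon$.
We claim that $D\subset F$.

Let $z\in D$ with $z\neq e$, and write $z=\lim u_{i}*s_{i}$ with $u_{i}\in Q_{i}$.
Since $U$ fixes $e$ and $s_{i}\to e$, we have $|u_{i}|\to\infty$.
Pass to a further subsequence so that $u_{i}y_{i}\to y\in\overline{Cx}$. Lemma~\ref{lem:transport}(2) gives $u_{i}*s_{i}\in V(u_{i}y_{i})$, and hence $z\in V(y)$.

The continua $Q_{i}u_{i}^{-1}$ contain $e$ and $u_{i}^{-1}$. Lemma~\ref{lem:limit} produces from them an $L$-ray $C'$ at $y$.
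Each $v\in C'$ has the form $\lim u_{i}'u_{i}^{-1}$ with $u_{i}'\in Q_{i}$, so
\[
|v*z|=\lim|u_{i}'*s_{i}|\leq\varepsilon.
\]
By Lemma~\ref{lem:bounded-fixed}, $L$ fixes $z$. Thus $z\in F(y)=F$, which proves the claim.

It follows that $Dx\subset\Lambda$ is a nontrivial continuum in an orbit of $N_{j+1}$. This contradicts the definition of the depth.
\end{proof}

\subsection{Construction of a polynomial curve}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Since $C$ is unbounded and $M$ is compact, there are $u,u'\in C$ with $|u'u^{-1}|\geq1$ such that $y=ux$ and $y'=u'x$ are arbitrarily close.
Write $y'=gy$ with $g$ small. Then $g\in N_{j}$ by~\eqref{eq:fiber}. Also $g\notin U$, because $U$ acts freely and $g\neq u'u^{-1}$.

We have $F=F(y)\subset V(y)$. By Lemma~\ref{lem:transport}(1) and Lemma~\ref{lem:drift},
\begin{equation}\label{eq:local-invariance}
z\in F\ \text{ and }\ |g*z|\leq\delta\quad\Longrightarrow\quad g*z\in F.
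\end{equation}
Consider the curve $q_{g}(t)=\exp(t\log g)*e$ in $S\cap N_{j}$. It is polynomial, of degree bounded in terms of $N$. We have $q_{g}(0)=e$ and $q_{g}(1)\neq e$, so it is unbounded on $[0,\infty)$.
Let $\tau_{g}$ be the first positive time at which $|q_{g}(t)|=\delta$. Then $\tau_{g}\to\infty$ as $g\to e$.
By~\eqref{eq:local-invariance} and induction, $q_{g}(n)\in F$ for all integers $0\leq n\leq\tau_{g}$.

The polynomials $t\mapsto q_{g}(\tau_{g}t)$ have bounded degree and are uniformly bounded on $[0,1]$. Along a sequence $g\to e$, they converge to a polynomial $q:\R\to S\cap N_{j}$ with
\[
q(0)=e,\qquad|q(1)|=\delta,\qquad q([0,1])\subset F.
\]
Put $\tilde q(t)=q(\tfrac{1+t}{2})\,q(\tfrac12)^{-1}$ and $\tilde x=q(\tfrac12)x$. Then $\tilde q$ is nonconstant, $\tilde q(0)=e$, and $\tilde q([-1,1])\tilde x\subset\Lambda$.

It remains to lengthen this arc. For large $n$, let $r_{n}$ be the least $r>0$ with $\max_{|t|\leq r}|A^{-n}\tilde q(t)|=1$. Since $A^{-1}$ expands $S$, we have $r_{n}\to0$.
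Along a subsequence, $t\mapsto A^{-n}\tilde q(r_{n}t)$ converges to a nonconstant polynomial $p:\R\to S\cap N_{j}$, and $f^{-n}\tilde x$ converges to a point $x'$. Then $p(\R)x'\subset\Lambda$.

By Theorem~\ref{thm:shah}, the closure of $p(\R)x'$ is a subnilmanifold $Hx'\subset\Lambda$. Its dimension is positive because $S$ acts freely. It lies in the compact orbit $N_{j}x'$, so $H\subset N_{j}$ by~\eqref{eq:fiber}.
\end{proof}

\section{Extra invariance}\label{sec:invariance}

Let $\Lambda$ have depth $j$. Let $k$ be the largest dimension of a subnilmanifold $Hx\subset\Lambda$ with $H\subset N_{j}$, and let $\Yc$ be the family of all such subnilmanifolds of dimension $k$.
By Proposition~\ref{prop:existence}, $k\geq1$. The map $f$ permutes $\Yc$.
A member $Y=Hx$ determines $H$, which we call the \emph{group of $Y$}.

\subsection{Finiteness}
A Hausdorff limit of members of $\Yc$ lies in $\Lambda$ and in a single $N_{j}$-orbit. So Theorem~\ref{thm:ms} and the maximality of $k$ give the following.

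\begin{obs}\label{obs:compact}
Every sequence in $\Yc$ has a subsequence of the form $g_{i}Y$, with $Y\in\Yc$ and $g_{i}\to e$.
\end{obs}

\begin{lem}\label{lem:normalize}
If $Y$ and $gY$ both belong to $\Yc$, then $g$ normalizes the group of $Y$.
\end{lem}
\begin{proof}
Let $\mathfrak n$ be the Lie algebra of $N$. For $Y=Hx\in\Yc$, choose a basis $\xi_{1},\dots,\xi_{k}$ of the Lie algebra of $H$ whose associated Haar measure gives $Y$ volume one. The vector $w(Y)=\xi_{1}\wedge\dots\wedge\xi_{k}\in\bigwedge^{k}\mathfrak n$ is well defined up to sign, and
\[
w(gY)=\pm\Ad(g)w(Y),\qquad w(fY)=\pm Aw(Y).
\]
By Observation~\ref{obs:compact}, $w$ is bounded on $\Yc$. Hence the two-sided $A$-orbit of each $w(Y)$ is bounded.

Grade $\mathfrak n$ and $\bigwedge^{k}\mathfrak n$ by the logarithms of the moduli of the eigenvalues of $A$. Then $w=w(Y)$ and $w'=\Ad(g)w$ both have degree zero.
Write $g=u^{-1}s$ with $u\in U$ and $s\in S$, so that $\Ad(s)w=\Ad(u)w'$.
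The left side is $w$ plus terms of negative degree. The right side is $w'$ plus terms of positive degree. Thus $w'=w$, and $\Ad(g)$ preserves the Lie algebra of $H$.
\end{proof}

\begin{cor}\label{cor:finite}
Only finitely many groups $H$ occur in $\Yc$. For each of them, the union $\Lambda_{H}$ of the members with group $H$ is compact. It lies in finitely many orbits of the normalizer of $H$, all of which are compact.
\end{cor}
\begin{proof}
In Observation~\ref{obs:compact}, the elements $g_{i}$ normalize the group of $Y$. So all terms of the subsequence have the same group as $Y$ and lie in the same orbit of its normalizer. These orbits are compact by \S\ref{sec:background}.
\end{proof}

Fix one of these groups $H$. It is invariant under a power $A^{m}$, so $H=H^{u}H^{s}$, where $H^{u}=H\cap U$ and $H^{s}=H\cap S$.

\begin{lem}\label{lem:dense}
The group $H$ is abelian. For every $x\in\Lambda_{H}$, both $H^{u}x$ and $H^{s}x$ are dense in $Hx$.
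\end{lem}
\begin{proof}
The group $H\cap N_{j+1}$ is connected, so it is trivial by the definition of the depth. Hence $H$ maps isomorphically onto a subspace $\bar H$ of $N_{j}/N_{j+1}$.
The lattice $H\cap\mathrm{Stab}(x)$ maps into $\Gamma_{j}$. So $\bar H$ is rational with respect to $\Gamma_{j}$, and the two rational structures on it agree.

Let $W$ be the smallest rational subspace containing the image of $H^{u}$. It is $A^{m}$-invariant. On $\bar H/W$, the map $A^{m}$ is a contraction and an automorphism of a lattice. Therefore $W=\bar H$, and $H^{u}x$ is dense by Kronecker's theorem. The argument for $H^{s}$ is the same.
\end{proof}

\subsection{Openness}

\begin{prop}\label{prop:open}
The set $\Lambda_{H}$ is open in $\Lambda$.
\end{prop}
\begin{proof}
We first claim that there is $0<\delta'\leq\varepsilon$ such that $H^{u}$ fixes every $s\in V(x)$ with $x\in\Lambda_{H}$ and $|s|\leq\delta'$.

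Otherwise, take $x_{i}\in\Lambda_{H}$ and $s_{i}\in V(x_{i})$, not fixed by $H^{u}$, with $s_{i}\to e$. We may assume that $Hx_{i}$ converges to some $Y\in\Yc$, whose group is again $H$.
Fix a norm on the Lie algebra $\mathfrak h^{u}$ of $H^{u}$. The polynomial $\xi\mapsto\exp(\xi)*s_{i}$ on $\mathfrak h^{u}$ is not constant. Let $R_{i}$ be the largest radius such that $|\exp(\xi)*s_{i}|\leq\varepsilon$ for $\|\xi\|\leq R_{i}$. Then $R_{i}\to\infty$.

Along a subsequence, the polynomials
\[
q_{i}(\xi)=\exp(R_{i}\xi)*s_{i}
\]
converge to a polynomial $q$ with $q(0)=e$ and $\max_{\|\xi\|\leq1}|q(\xi)|=\varepsilon$. By Observation~\ref{obs:action}(3), $q$ takes values in $S\cap N_{j+1}$. By Lemma~\ref{lem:transport}(2),
\begin{equation}\label{eq:slice}
q_{i}(\xi)\exp(R_{i}\xi)\,x_{i}\in\Lambda\qquad\text{for }\|\xi\|\leq1.
\end{equation}
Fix $\xi$ with $\|\xi\|<1$, and pass to a further subsequence along which $\exp(R_{i}\xi)x_{i}$ converges to a point $y\in Y$.
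For $\eta\in\mathfrak h^{u}$, apply~\eqref{eq:slice} at $\xi+\eta/R_{i}$. Since $H$ is abelian, the limit gives $q(\xi)\exp(\eta)y\in\Lambda$. By Lemma~\ref{lem:dense}, $q(\xi)Y\subset\Lambda$.

This holds for all $\xi$ in the open unit ball, and hence in the closed one. For any $y_{0}\in Y$, the set $\{q(\xi)y_{0}\mid\|\xi\|\leq1\}$ is then a nontrivial continuum in $\Lambda\cap N_{j+1}y_{0}$. This contradicts the definition of the depth and proves the claim.

Now let $x\in\Lambda_{H}$ and $s\in V(x)$ with $|s|\leq\delta'$. By the claim and Lemma~\ref{lem:transport}(2), $sH^{u}x\subset\Lambda$. By Lemma~\ref{lem:dense}, $sHx\subset\Lambda$.
This set is a compact orbit of $sHs^{-1}\subset N_{j}$, so it belongs to $\Yc$. Its group is $H$ by Lemma~\ref{lem:normalize}. Thus $sx\in\Lambda_{H}$.

Applying the same reasoning to $f^{-1}$ gives the analogous statement for small unstable displacements.
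Every point of $\Lambda$ close to $x$ has the form $usx$ with $u$ and $s$ small, and then $sx\in\Lambda$ by~\eqref{eq:lps}. We get first $sx\in\Lambda_{H}$ and then $usx\in\Lambda_{H}$.
\end{proof}

\subsection{Endgame}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show by induction on $\dim N$ that a locally maximal set is a finite disjoint union of blocks for a power of $f$. Note that a block for $f^{m}$ is a block for every positive power of $f^{m}$.
A totally disconnected locally maximal set is itself a block, with $P=N$ and $H=\{e\}$. This covers the case $\dim N=0$.

Suppose that $\Lambda$ is not totally disconnected, and define $j$, $k$ and $\Yc$ as above.
By Corollary~\ref{cor:finite} and Proposition~\ref{prop:open}, each $\Lambda_{H}$ is open and closed in $\Lambda$.
Discarding overlaps if there are any, we may partition $\bigcup_{H}\Lambda_{H}$ into finitely many open and closed subsets $\Lambda'$ of $\Lambda$ with the following properties. Each $\Lambda'$ is invariant under a power of $f$, is contained in one $\Lambda_{H}$, and lies in one compact orbit $X$ of the normalizer $P$ of $H$.
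Since $H$-orbits are connected, $\Lambda'$ is $H$-invariant.

A power of $f$ preserves $\Lambda'$ and $X$, and induces a hyperbolic affine map of the nilmanifold $H\backslash X$.
The image of $\Lambda'$ satisfies~\eqref{eq:lps}, because small elements of the stable and unstable subgroups of $P/H$ lift to small elements of $P\cap S$ and $P\cap U$. So this image is locally maximal.
As $\dim P/H<\dim N$, it is a finite disjoint union of blocks for a further power.
The preimage in $X$ of such a block is a block: its two subgroups are the preimages in $P$ of the corresponding subgroups of $P/H$. This proves the assertion for $\Lambda'$.

The remaining set $\Lambda\setminus\bigcup_{H}\Lambda_{H}$ is invariant, and it is open and closed in $\Lambda$. Hence it is locally maximal. It contains no member of $\Yc$.
If it is not totally disconnected, its pair $(j,k)$ is therefore lexicographically smaller than that of $\Lambda$. After finitely many repetitions, what remains is empty or totally disconnected. This completes the induction.

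Conversely, consider a block as in Definition~\ref{def:block}, and let $x$ and $usx$ be two of its points with $u$ and $s$ small.
Since $X$ is a compact embedded orbit, $us\in P$. Since $P$ is invariant, $u,s\in P$. Property~\eqref{eq:lps} for $T$ now shows that $sx$ lies in the block.
A finite disjoint union of blocks therefore satisfies~\eqref{eq:lps}.
\end{proof}

\section{Examples and an application to premaximal sets}\label{sec:applications}

\subsection{Examples}

\begin{ex}
Let $f$ be a hyperbolic automorphism of $\T^{d}$. Theorem~\ref{thm:main} says that, up to finite unions and powers, all locally maximal sets arise in one way. One divides by an invariant subtorus, chooses an embedded subshift of finite type in the quotient, and takes its preimage.
\end{ex}

\begin{ex}
The group $H$ need not be normal in $N$. Consider the Borel--Smale example~\cite{smale}.
Here $N$ is the product of two copies of the Heisenberg group, with coordinates $(x_{i},y_{i},z_{i})$ for $i=1,2$. The lattice $\Gamma$ is the Heisenberg group over $\Z[\sqrt3]$, embedded by the two real places.
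Let $\lambda=2+\sqrt3$, and let $a,b$ be integers with $ab(a+b)\neq0$. The automorphism $A$ multiplies $(x_{1},y_{1},z_{1})$ by $(\lambda^{a},\lambda^{b},\lambda^{a+b})$, and $(x_{2},y_{2},z_{2})$ by the inverse factors.

Let $H$ be the $(x_{1},x_{2})$-plane. Its normalizer is $P=\{y_{1}=y_{2}=0\}$. For $X=P\Gamma/\Gamma$, the quotient $H\backslash X$ is a $2$-torus with a hyperbolic automorphism.
A horseshoe in it gives a block which is a Cantor family of $2$-tori. By Corollary~\ref{cor:finite} and Proposition~\ref{prop:open}, or by Theorem~\ref{thm:main} itself, no such family can accumulate on one of its tori from the $y$-directions.
\end{ex}

\subsection{Infranilmanifolds}

\begin{proof}[Proof of Corollary~\ref{cor:infranil}]
A locally maximal hyperbolic set is a Smale space by the shadowing lemma.
Conversely, suppose that $f|_{\Lambda}$ has the shadowing property, and let $x,y\in\Lambda$ be close. Some point of $\Lambda$ shadows the past of $y$ followed by the future of $x$. That point is the intersection of the local unstable manifold of $y$ with the local stable manifold of $x$. So $\Lambda$ has local product structure, and is locally maximal.

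The maximal normal nilpotent subgroup of the fundamental group is characteristic and has finite index. So $f$ lifts to an Anosov diffeomorphism of a finite cover which is a nilmanifold, and the preimage $\hat\Lambda$ of $\Lambda$ is locally maximal.
By~\cite{manning}, the lift is topologically conjugate to a hyperbolic affine map. Conjugacies preserve local maximality.
By Theorem~\ref{thm:main}, $\hat\Lambda$ is a finite disjoint union of locally trivial bundles with nilmanifold fibers and totally disconnected bases.
The map $\hat\Lambda\to\Lambda$ is a finite covering, and each component of $\hat\Lambda$ covers a component of $\Lambda$. Both assertions follow.
\end{proof}

\subsection{Premaximal sets}

\begin{proof}[Proof of Theorem~\ref{thm:premaximal}]
(1) Finite intersections of locally maximal sets are locally maximal. So a premaximal set $K$ is the intersection of a decreasing sequence of locally maximal sets $\Lambda_{i}$.
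For $x\in K$, the components $Y_{i}$ of $x$ in $\Lambda_{i}$ form a decreasing sequence of subnilmanifolds. By dimension, this sequence is eventually equal to some $Y$.
Then $Y\subset K$, and $Y$ contains the component of $x$ in $K$. So $Y$ is that component.

(2) All three properties are invariant under topological conjugacy, so we may assume that $f$ is linear. By total irreducibility, no power of $A$ preserves a proper nonzero rational subspace. Thus in every block, $H$ is either trivial or all of $\R^{d}$.
By Theorem~\ref{thm:main}, every locally maximal set other than $\T^{d}$ is totally disconnected, and so are its subsets.
A totally disconnected hyperbolic set is premaximal by Anosov's theorem~\cite{anosov}.
Finally, a premaximal set $K\neq\T^{d}$ lies in a locally maximal set other than $\T^{d}$, by definition.
\end{proof}

For $d\geq3$, the positive-dimensional invariant sets of Hancock and Przytycki are not totally disconnected. So every totally irreducible Anosov diffeomorphism of $\T^{d}$ with $d\geq3$ has proper compact invariant sets which lie in no proper locally maximal set.

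\end{document}
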